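\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\wc}{\wedge_{\C}}

\title{\bf An Existence Theorem for Holomorphic Curves in\\ Almost K\"ahler Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,\w)$ be a closed symplectic four-manifold with integral symplectic class. We prove that for \emph{every} compatible almost complex structure $J$, all large multiples of $[\w]$ are represented by smooth embedded $J$-holomorphic curves, which can be made to pass through any given finite set. There is no hypothesis on $b^+$, and $J$ is not perturbed. The Lefschetz theorem on $(1,1)$ classes follows for these manifolds. We also show that the degree needed cannot be bounded independently of $J$.
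\end{abstract}

\bigskip

A compact K\"ahler surface with integral K\"ahler class contains many curves. By the theorems of Kodaira and Bertini, there are smooth ones in every large multiple of that class. This paper asks whether integrability is needed for this. Given a closed symplectic four-manifold $(X,\w)$ with integral class and a compatible almost complex structure $J$, is $k[\w]$ represented by a $J$-holomorphic curve when $k$ is large?

Two partial answers are known. Donaldson \cite{D} constructed symplectic surfaces in the class $k[\w]$. They are holomorphic for an almost complex structure within $O(k^{-1/2})$ of $J$, but that structure changes with $k$. When $b^+=1$, Taubes' work \cite{T} and wall-crossing \cite{LL} give curves for $J$ itself. These are embedded if $J$ is generic, and otherwise may be singular or have multiple components (see \cite{LZ}, \cite{MO}). When $b^+>1$ the second method is unavailable: Taubes' invariants are non-zero in only finitely many classes, and they never count curves through a general point. On a torus or a K3 surface they detect no curves at all.

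We show that the answer is always yes. The one condition involves the finite-dimensional space
$$
\cH=\{\,h\in\Omega^2(X)\ |\ dh=0,\ \ h(J\cdot,J\cdot)=-h\,\}
$$
of closed anti-invariant forms. These vanish on complex lines, so the class of any $J$-holomorphic curve is orthogonal to $\cH$. The class $[\w]$ is always orthogonal to $\cH$. Throughout, we identify homology and cohomology by Poincar\'e duality.

\begin{theorem}[Existence Theorem]\label{main}
Let $(X,\w)$ be a closed connected symplectic four-manifold, let $\Omega\in H^2(X;\Z)$ be a lift of $[\w]$, and let $J$ be any $\w$-compatible almost complex structure. Fix $d>0$ and a class $A\in H^2(X;\Z)$ orthogonal to $\cH$, for instance $A=0$. Then there is a $k_0$ with the following property. For every $k\geq k_0$ and every finite set $S\subset X$ whose points are at mutual distance at least $d$, the class $k\Omega+A$ is represented by a smooth, connected, embedded $J$-holomorphic curve $C_k$ containing $S$. The curves can be chosen so that $\frac1k C_k\to\w$ as currents.
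\end{theorem}

The proof rests on an idea of Lee and Parker \cite{LP}. On a K\"ahler surface each $h\in\cH$ determines an almost complex structure $J_h$, introduced by Lee \cite{L}. The Image Localization Lemma of \cite{LP} says that a $J_h$-holomorphic curve in a $(1,1)$ class lies in the zero set of $h$, and so is $J$-holomorphic. Lee and Parker fix $h\neq0$ and use this to exclude curves. We treat $h$ as an unknown and use it to produce them. We show that Donaldson's surface can be deformed to a $J_h$-holomorphic curve for some small $h\in\cH$ over which we have no further control. The localization lemma, which does not need integrability, then shows that the curve is $J$-holomorphic.

For K\"ahler surfaces, the fact that $\cH$ accounts for all obstructions is the semiregularity of Kodaira and Spencer \cite{KS}. Our analytic task is to prove a quantitative version without sheaves. The linearized equation cannot be solved using only displacements on Donaldson's scale $k^{-1/2}$. We solve it with a sum of two terms. One is a slowly varying vector field on $X$, found by Hodge theory, which moves many sheets of the surface together. The other is a correction on the scale $k^{-1/2}$, found from the positivity of the line bundle.

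\medskip

The first consequence is an almost K\"ahler form of the Lefschetz theorem on $(1,1)$ classes.

\begin{cor}\label{lefschetz}
For $(X,\w,J)$ as in Theorem~\ref{main} and $A\in H^2(X;\Z)$, the following are equivalent:
\begin{enumerate}
\item[(a)] the real class of $A$ contains a closed $J$-invariant form;
\item[(b)] $A$ is orthogonal to $\cH$;
\item[(c)] $A=[C]-[C']$ for embedded $J$-holomorphic curves $C$ and $C'$.
\end{enumerate}
\end{cor}

When $\cH=0$ the integrality hypothesis can be dropped.

\begin{cor}\label{generic}
Let $J$ be an almost complex structure on a closed connected four-manifold that is compatible with some symplectic form, and suppose that $\cH=0$. Then every finite set lies on a connected embedded $J$-holomorphic curve, every integral class is a difference of two such curves, and every $J$-compatible symplectic form is a weak limit of positive multiples of such curves.
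\end{cor}

The condition $\cH=0$ is open and dense among almost complex structures \cite{TWZZ}. By the recent preprint \cite{O} on Donaldson's tamed-to-compatible question, ``compatible with'' can be replaced by ``tamed by'' in the hypothesis of Corollary~\ref{generic}. Granting that result, which is not used in any of our proofs, a generic tame $J$ on a torus or K3 surface has curves through every point, although its Gromov-Witten invariants in non-zero classes vanish. One also gets a converse to the construction of \cite{LP}: if the closed curves of a tame $J$ miss even one point, then $J$ has a non-zero closed anti-invariant form.

The structures $J_h$ of \cite{LP} on a projective K3 surface are tamed by the K\"ahler form, and for $h\neq0$ they have no curves in multiples of its class. Thus Theorem~\ref{main} fails if $\w$ only tames $J$. A variant of the same construction shows that $k_0$ is not locally bounded as a function of the compatible structure $J$.

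\begin{theorem}\label{sharp}
Let $(X,\w,J_0)$ be a closed K\"ahler surface, $\alpha$ a holomorphic 2-form, and $p$ a point with $\alpha(p)\neq0$. For each $\Lambda>0$ there are $\w$-compatible almost complex structures $J$, arbitrarily $C^\infty$-close to $J_0$, such that no closed $J$-holomorphic curve of area at most $\Lambda$ passes through $p$.
\end{theorem}

It follows that Hutchings' capacities $c_j^{\rm Alt}$, $j\geq1$, of \cite{H} are infinite for all closed K\"ahler surfaces with $p_g>0$, including the standard torus. Beiner \cite{B} applied the Lee-Parker structures to capacities of closed four-manifolds, and pointed out that his argument does not reach $c_j^{\rm Alt}$ because those structures are not compatible.

Sections 1 and 2 treat anti-invariant forms and the localization lemma. Section 3 recalls Donaldson's sections and solves a $\db$-equation. The equation for the curve is set up in Section 4, and its linearization is inverted in Section 5. Theorem~\ref{main} and its corollaries are proved in Section 6, and Theorem~\ref{sharp} in Section 7.

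\section{Anti-invariant forms}

Fix a closed almost K\"ahler four-manifold $(X,\w,J)$, with metric $g=\w(\cdot,J\cdot)$ and Levi-Civita connection $\nabla$. Write $\Lambda_J^-$ for the bundle of anti-invariant 2-forms and $\beta^-$ for the anti-invariant part of a 2-form $\beta$. Sections of $\Lambda_J^-$ are self-dual, and their wedge product with any $J$-invariant form is zero (see \cite{DLZ}).

As in \cite{L}, each $\varphi\in\Lambda_J^-$ defines an endomorphism $K_\varphi$ by $g(u,K_\varphi v)=\varphi(u,v)$. It is skew-adjoint and anti-commutes with $J$. We normalize $|\varphi|$ so that $K_\varphi^2=-|\varphi|^2$.

Call an endomorphism $\mu$ of $TX$ \emph{antilinear} if $\mu J=-J\mu$. It then determines an anti-invariant form
$$
(\mu\cdot\w)(u,v)=\w(\mu u,v)+\w(u,\mu v).
$$
We need two kinds of antilinear endomorphisms: those of the form $JK_\varphi$, and, for a vector field $W$, the endomorphism $\mu_W=-\frac12J\,L_WJ$. Explicitly,
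\begin{equation}\label{muW}
\mu_W(u)=\tfrac12\left(\nabla_uW+J\nabla_{Ju}W\right)-\tfrac12J(\nabla_WJ)u .
\end{equation}

\begin{lemma}\label{algebra}
We have $(JK_\varphi)\cdot\w=2\varphi$ and $\mu_W\cdot\w=(d\,\iota_W\w)^-$.
\end{lemma}
\pf The first form is $-g(K_\varphi u,v)+g(u,K_\varphi v)=2\varphi(u,v)$. For the second, apply $L_W$ to the identity $\w(J\cdot,J\cdot)=\w$. This gives
$-2(L_W\w)^--(J\,L_WJ)\cdot\w=0$.
\qed

Together these two kinds account for all anti-invariant forms.

\begin{lemma}\label{hodge}
Fix $\theta\in(0,1)$ and $d>0$, and let $x_1,\dots,x_m\in X$ have mutual distance at least $d/2$. Given a smooth section $\varphi$ of $\Lambda_J^-$ and vectors $y_i\in T_{x_i}X$, there are a vector field $W$ and an $h\in\cH$, depending linearly on $(\varphi,y)$, with
$$
(\mu_W+JK_h)\cdot\w=\varphi,\qquad W(x_i)=y_i .
$$
They satisfy $\|h\|\leq c\|\varphi\|_{C^0}$ and
$\|W\|_{C^{j+1,\theta}}\leq c_j\big(\|\varphi\|_{C^{j,\theta}}+\sum|y_i|\big)$ for $j\geq0$, with constants independent of the $x_i$.
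\end{lemma}
\pf The operator $\psi\mapsto(dd^*\psi)^-$ on sections of $\Lambda_J^-$ is self-adjoint, with quadratic form $\|d^*\psi\|^2$ (cf.\ \cite{Le}). Since $\psi$ is self-dual, the operator is elliptic and its kernel is $\cH$. Hence $\varphi=(dd^*\psi)^-+2h$, where $2h$ is the $L^2$ projection of $\varphi$ to $\cH$ and $\psi\perp\cH$. Define $W'$ by $\iota_{W'}\w=d^*\psi$. Lemma~\ref{algebra} and the Schauder estimates give the first equation and the bounds for $W'$.

Now add to $W'$ Hamiltonian vector fields, supported in the balls of radius $d/4$ about the $x_i$, whose values at $x_i$ are $y_i-W'(x_i)$. These can be generated by cut-off linear functions. They do not change $d\,\iota_W\w$, and they obey the same bounds.
\qed

\section{The Localization Lemma}

For $h\in\cH$ we have $(JK_h)^2=-|h|^2$, so $1+JK_h$ is invertible. Following \cite{L} and \cite{LP}, put
\begin{equation}\label{Jh}
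J_h=(1+JK_h)^{-1}J\,(1+JK_h).
\end{equation}
The next statement is the Image Localization Lemma of \cite{LP}, for immersions. We include the proof to make clear that $J$ need not be integrable.

\begin{lemma}\label{localization}
Let $u:Z\to X$ be a $C^1$ immersion of a closed connected oriented surface whose tangent planes are $J_h$-invariant. If $u_*[Z]$ is orthogonal to $\cH$, then $h$ vanishes at every point of $u(Z)$, and the tangent planes are $J$-invariant.
\end{lemma}
\pf Write a tangent vector as $v=(1-JK_h)w$. Then $J_hv=(1-JK_h)Jw=Jw-K_hw$. Because $JK_h$ is skew-adjoint,
$$
h(v,J_hv)=g\big(w-JK_hw,\ |h|^2w-JK_hw\big)=2|h|^2|w|^2 .
$$
Thus $u^*h$ has a fixed sign, and vanishes only where $h$ does. Since $h$ is closed, $\int_Zu^*h$ is the pairing of $[h]$ with $u_*[Z]$, which is zero. So $h=0$ and $J_h=J$ along $u(Z)$.
\qed

It therefore suffices to find a $J_h$-holomorphic curve in the class $k\Omega+A$, for any $h\in\cH$ whatever.

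\section{Approximately holomorphic sections}

Let $L$ be a hermitian line bundle with $c_1(L)=\Omega$ and curvature $-2\pi i\w$. Let $E$ be a hermitian line bundle with connection and $c_1(E)=A$. Set
$$
L_k=E\otimes L^k,\qquad g_k=kg,\qquad \w_k=k\w,\qquad \ep=k^{-1/2}.
$$
In Sections 3--6 we take $k$ large and use the following conventions. Fix $\ga=\frac12$. The symbols $|\cdot|_j$ and $|\cdot|_{j,\ga}$ denote $C^j$ and H\"older norms for $g_k$, with H\"older quotients taken over distances at most 1, and $|\cdot|_\ga=|\cdot|_{0,\ga}$. Norms taken with $g$ are marked as such, and $\|h\|$ is a fixed norm on $\cH$. We write $a\lesssim b$ if $a\leq cb$ with $c$ independent of $k$ and $S$. A term $O(a)$ is one whose norm $|\cdot|_\ga$ is $\lesssim a$.

The pointwise norm of an endomorphism is the same for $g$ and $g_k$, while the $g$-length of a vector is $\ep$ times its $g_k$-length. All derivatives of $J$ are $O(\ep)$, and the curvature of $L_k$ is $F=-2\pi i\w_k+O(\ep^2)$. On $g_k$-balls of fixed radius, in normal coordinates and radial gauge, the metric, $J$ and the connection agree with the standard ones on $\C^2$ up to errors of order $\ep$ in every $C^j$ norm. In particular, interior elliptic estimates hold uniformly in $k$.

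We use the following theorem of Donaldson \cite{D}. The version with the twist $E$ and with bounds on all derivatives is due to Auroux \cite{A1}, \cite{A2}.

\begin{theorem}\label{donaldson}
There are $\eta>0$ and, for all large $k$, sections $s$ of $L_k$ such that $|s|_j\lesssim1$ and $|\db s|_j\lesssim\ep$ for each $j$, and $|\partial s|\geq\eta$ wherever $|s|\leq\eta$. The zero set $Z$ of $s$ is a connected symplectic surface in the class $k\Omega+A$.
\end{theorem}

On the set $\{|s|<\eta\}$, let $n:L_k\to TX$ be the complex-linear right inverse of $\partial s$ with image orthogonal to $\ker\partial s$. It has uniformly bounded derivatives. So does the tangent plane field of $Z$, which differs from the complex line field $\ker\partial s$ by $O(\ep)$.

\begin{lemma}\label{dense}
Every point of $X$ is within $g_k$-distance $\lesssim1$ of $Z$, and $\frac1kZ\to\w$ as currents.
\end{lemma}
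\pf Where $0<|s|\leq\eta$, the gradient of $|s|$ has length at least $\eta/2$. Following it downward shows that a point with $|s|\leq\eta/2$ is within distance 1 of $Z$. So if a ball of radius $r+1$ misses $Z$, then $|\nabla s/s|\lesssim1$ on the concentric ball of radius $r$. Integrating $F=d(\nabla s/s)$ over a complex coordinate disk of radius $r$ gives $r^2\lesssim r$, which bounds $r$.

The second statement is proved as in \cite{D}. For a 2-form $\beta$, Stokes' theorem bounds the difference between $\int_Z\beta$ and $\frac{i}{2\pi}\int_XF\wedge\beta$ by a multiple of $\int_X|\nabla s/s|_g\,d{\rm vol}_g$. By transversality, $1/|s|$ has uniformly bounded average on unit $g_k$-balls, so this integral is $\lesssim k^{1/2}$.
\qed

The curvature of $L_k$ links Section 1 to the section $s$.

\begin{lemma}\label{identity}
(a) If $\mu$ is an antilinear endomorphism of $TX$, then $\partial s\circ\mu$ is an $L_k$-valued $(0,1)$-form, and
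$$
\db(\partial s\circ\mu)=-2\pi i\,(\mu\cdot\w_k)^{0,2}\,s+O\big(|\nabla\mu|_\ga+\ep|\mu|_\ga\big).
$$
(b) If $\sigma$ is a section of $L_k$, then $\partial s\circ\mu_{n\sigma}=\db\sigma+O(\ep|\sigma|_\ga)$ along $Z$.
\end{lemma}
\pf Let $u\in T^{0,1}X$ and let $v$ be any complex tangent vector. Since $\db s$, $\nabla\db s$ and $\nabla J$ are $O(\ep)$, the tensor $\nabla^2s(v,u)$ is $O(\ep)$. Commuting the two derivatives gives
\begin{equation}\label{commute}
(\nabla_u\partial s)(v)=-2\pi i\,\w_k(u,v)\,s+O(\ep).
\end{equation}
For $u,v\in T^{0,1}X$, the left side of (a) equals $(\nabla_u\partial s)(\mu v)-(\nabla_v\partial s)(\mu u)$ up to the stated error. Now (a) follows from (\ref{commute}).

For (b), put $V=n\sigma$ and apply $\db$ to $\sigma=\partial s(V)$. By (\ref{commute}), the term in which $\partial s$ is differentiated is $O(\ep|\sigma|_\ga)$ along $Z$. By (\ref{muW}), the other term is $\partial s\circ\mu_V+O(\ep|\sigma|_\ga)$.
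\qed

We also need Kodaira vanishing in H\"older norms.

\begin{lemma}\label{vanishing}
For each smooth $L_k$-valued $(0,1)$-form $b$ there is a section $\sigma$ of $L_k$, depending linearly on $b$, with
$$
|\sigma|_{1,\ga}\lesssim|b|_\ga\qquad\text{and}\qquad
|\db\sigma-b|_\ga\lesssim|\db b|_\ga+\ep|b|_\ga .
$$
\end{lemma}
\pf Let $D=\db\oplus\db^*$ and $\Delta_q=D^*D$ on $L_k$-valued $(0,q)$-forms, for $q=1,2$. In the flat model, the Bochner-Kodaira formula reads $\|D\tau\|^2=\|\nabla^{0,1}\tau\|^2+c_0q\|\tau\|^2$ in $L^2$ norms, with $c_0>0$. On $X$ it holds with an error $\lesssim\ep\|\tau\|(\|\tau\|+\|\nabla\tau\|)$. Integration by parts gives $\|\nabla\tau\|\lesssim\|\nabla^{0,1}\tau\|+\|\tau\|$. We obtain the well-known spectral gap $\|\tau\|\lesssim\|D\tau\|$ (cf.\ \cite{MM}), so $\Delta_q$ is invertible.

For $x\in X$ let $\lambda=\exp(-\delta\,{\rm dist}_{g_k}(x,\cdot))$. Then
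$$
\|D(\lambda\tau)\|^2\leq{\rm Re}\,\langle\lambda\Delta_q\tau,\lambda\tau\rangle+c\,\delta^2\|\lambda\tau\|^2 .
$$
For a small fixed $\delta$, the gap gives $\|\lambda\tau\|\lesssim\|\lambda\Delta_q\tau\|$. This is $\lesssim|\Delta_q\tau|_0$, because $g_k$-balls of radius $r$ have volume $\lesssim r^4$. Interior estimates near each $x$ now yield
\begin{equation}\label{green}
|\tau|_{2,\ga}\lesssim|\Delta_q\tau|_\ga .
\end{equation}

Set $\sigma=\db^*\Delta_1^{-1}b$ and $\tau=\db\Delta_1^{-1}b$. Then $b=\db\sigma+\db^*\tau$ and $|\sigma|_{1,\ga}\lesssim|b|_\ga$. Applying $\db$ gives $\Delta_2\tau=\db b-\db\,\db\sigma$. The operator $\db\,\db$ has order one, and its coefficients are the Nijenhuis tensor and $F^{0,2}$. So $\db\,\db\sigma=O(\ep|\sigma|_{1,\ga})$, and (\ref{green}) gives the required bound on $\db^*\tau$.
\qed

\section{The equation and its linearization}

We now write down an equation for $J_h$-holomorphic surfaces near $Z$. Let $S=\{p_1,\dots,p_m\}$. By Lemma~\ref{dense}, $p_i=\exp_{x_i}v_i$ for some $x_i\in Z$ and $|v_i|_g\lesssim\ep$. Let $\Lambda^2_\C TX$ be the complex exterior square of $(TX,J)$. Two independent real vectors span a $J$-invariant plane exactly when their product $\wc$ in this bundle is zero.

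Consider the Banach spaces
$$
\mathcal X=C^{1,\ga}(Z;TX)\oplus\cH,\qquad
\mathcal Y=C^{0,\ga}(Z;\Lambda^2_\C TX)\oplus\bigoplus_iT_{x_i}X
$$
with the norms
\begin{equation}\label{norms}
\|(V,h)\|=\ep|V|_0+|\nabla V|_\ga+\|h\|,\qquad
\|(\xi,y)\|=|\xi|_\ga+\sum|y_i|_g .
\end{equation}
The weight $\ep$ is important. It allows displacements much larger than the spacing between the sheets of $Z$.

For small $(V,h)\in\mathcal X$, let $u_V(x)=\exp_xV(x)$. Let $\Pi$ be parallel transport from $u_V(x)$ back to $x$ along this geodesic, using the connection $\nabla-\frac12J\nabla J$, which preserves $J$. Put $B=\Pi\circ(1+JK_h)\circ du_V$ and define
$$
\cF(V,h)=\big(Be_1\wc Be_2,\ \ (V(x_i)-v_i)_i\big)\in\mathcal Y,
$$
where $e_1,e_2$ is any oriented $g_k$-orthonormal frame of $TZ$. By (\ref{Jh}), $\cF(V,h)=0$ says that the immersion $u_V$ has $J_h$-invariant tangent planes and takes $x_i$ to $p_i$.

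\begin{lemma}\label{quadratic}
We have $\|\cF(0,0)\|\lesssim\ep$. On a ball in $\mathcal X$ whose radius is independent of $k$, the map $\cF$ is $C^2$ and $\|d^2\cF\|\lesssim1$.
\end{lemma}
\pf The first claim holds because $TZ$ is within $O(\ep)$ of a complex line field. For the second, write
$$
B=B_1(V,h)+B_2(V,h)\circ\nabla V .
$$
Here $B_1,B_2$ are smooth endomorphism-valued functions on a neighborhood of the zero section of $TX\times\cH$. They do not depend on $k$, since the exponential map and the connections are unchanged by scaling the metric. The norm (\ref{norms}) controls the $g$-length of $V$, the Lipschitz constant of $V:(Z,g_k)\to(TX,g)$, and $|\nabla V|_\ga$. The claim follows from the product and chain rules in H\"older spaces.
\qed

For a real-linear map $T:TZ\to TX$, set
$$
\langle T\rangle=Te_1\wc e_2+e_1\wc Te_2 .
$$
Then $d\cF_0(V,h)=\big(\cL(V,h),(V(x_i))_i\big)$, where
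\begin{equation}\label{lin}
\cL(V,h)=\big\langle\,\nabla V-\tfrac12J\nabla_VJ+JK_h\,\big\rangle .
\end{equation}
To compare $\cL$ with operators on $X$, define
$$
\rho(b)=\langle n\circ b\rangle
$$
for each $L_k$-valued $(0,1)$-form $b$. Thus $\rho$ is a complex-linear bundle map over $Z$.

\begin{lemma}\label{linearization}
For a vector field $W$ on $X$, an $h\in\cH$ and a section $\sigma$ of $L_k$,
\begin{align*}
\cL(W,h)&=\rho\big(\partial s\circ(\mu_W+JK_h)\big)+O\big(\ep(\ep|W|_0+|\nabla W|_\ga+\|h\|)\big),\\
\cL(n\sigma,0)&=\rho(\db\sigma)+O(\ep|\sigma|_{1,\ga}).
\end{align*}
\end{lemma}
\pf The vectors $e_1,e_2$ are within $O(\ep)$ of the complex line $\ker\partial s$. Hence $\langle T\rangle=O(\ep|T|_\ga)$ for any endomorphism $T$ of $TX|_Z$ that is complex-linear, or that takes values in $\ker\partial s$. Let $\mu=\mu_W+JK_h$. By (\ref{muW}), the endomorphism in (\ref{lin}) differs from $\mu$ by one of the first type. Also $\mu$ differs from $n\circ\partial s\circ\mu$ by one of the second type. This proves the first formula. It uses $W$ only near $Z$, so the second follows from it and Lemma~\ref{identity}b.
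\qed

\section{A right inverse}

This section contains the main estimate. Put
$$
R=\ep^{-1/8}.
$$
In the metric $g_k$, this length is much larger than 1 and much smaller than the diameter of $X$.

\begin{prop}\label{inverse}
For large $k$, the operator $d\cF_0:\mathcal X\to\mathcal Y$ has a right inverse $Q$ with $\|Q\|\lesssim R^2=\ep^{-1/4}$.
\end{prop}

We first move the problem from $Z$ to $X$. The next lemma imitates the connecting map $H^1(Z,L_k)\to H^2(X,\mathcal O)$ of the integrable case.

\begin{lemma}\label{extension}
For each $\xi\in C^{0,\ga}(Z;\Lambda^2_\C TX)$ there are a section $\sigma$ of $L_k$, a smooth $L_k$-valued $(0,1)$-form $b$ and a smooth $(0,2)$-form $\nu$ on $X$, all depending linearly on $\xi$, such that $|\sigma|_{1,\ga}+|b|_{1,\ga}+|\nu|_\ga\lesssim|\xi|_\ga$ and
$$
\rho(\db\sigma+b)=\xi+O(\ep|\xi|_\ga),\qquad
\db b=\nu\,s+O(\ep|\xi|_\ga).
$$
\end{lemma}
\pf At $x\in Z$ take unitary $g_k$-normal coordinates $(z,z')$ in which $\ker\partial s(x)$ is the $z$-axis. In radial gauge, $t=\exp\big(-\frac\pi2(|z|^2+|z'|^2)\big)$ is a local frame of $L_k$. Put $w=s/t$. By Theorem~\ref{donaldson} and the inverse function theorem, $(z,w)$ is a chart onto a polydisk $\{|z|,|w|<3r\}$, with $r$ independent of $x$ and $k$. The chart and its inverse have uniformly bounded derivatives, and in it $Z=\{w=0\}$. The forms $\db z$, $\db w$ and $\db t$ are of order $\ep$ in every $C^j$ norm.

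Cover $Z$ by the disks $\{|z|<r/2\}$ of a family of such charts with bounded overlap in $X$. Using a partition of unity with bounded derivatives, we may assume that $\xi$ is supported in $\{|z|<r\}$ in one chart.

Let $\beta=(d\bar z)^{0,1}\otimes t$. Then $\db\beta=O(\ep)$. Also $\rho(\beta)=-2i\,e_1\wc n\beta(e_1)+O(\ep)$, and this is bounded away from zero. So $\xi=f(z)\rho(\beta)$ with $|f|_\ga\lesssim|\xi|_\ga$.

Let $\hat f$ be the Cauchy transform of $f$. It satisfies $\hat f_{\bar z}=f$ and $|\hat f|_{1,\ga}\lesssim|f|_\ga$, and it is holomorphic for $|z|>r$. Fix a cutoff function $\chi$ on $\C$ that equals 1 on the disk of radius $3r/2$ and is supported in the disk of radius $2r$. Then $f_1=-\chi_{\bar z}\hat f$ is smooth, and each of its $C^j$ norms is $\lesssim|f|_0$. Define
\begin{gather*}
\sigma=\chi(z)\chi(w)\hat f(z)\,t,\qquad b=f_1(z)\chi(w)\,\beta,\\
\nu=f_1(z)\,\frac{\chi_{\bar w}(w)}{w}\,(d\bar w\wedge d\bar z)^{0,2}.
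\end{gather*}
The form $\nu$ is smooth because $\chi_{\bar w}$ vanishes near $w=0$. Along $Z$ we have $\db\sigma=(f-f_1)\beta+O(\ep|\xi|_\ga)$, which gives the first equation. The second follows by differentiating $b$ and using $s=wt$.
\qed

\noindent{\bf Proof of Proposition~\ref{inverse}.}
Let $(\xi,y)\in\mathcal Y$ have norm 1, and take $\sigma,b,\nu$ from Lemma~\ref{extension}. We construct an approximate preimage of $(\xi,y)$ in three linear steps.

\medskip
\noindent{\em Step 1: average $\nu$ on the scale $R$.}
Let $\Delta=\db\,\db^*$ be the $g_k$-Laplacian on ordinary $(0,2)$-forms. It is $\ep^2$ times a fixed operator of Laplace type on $(X,g)$. Put
$$
\nu_R=e^{-R^2\Delta}\nu,\qquad \psi=\int_0^{R^2}e^{-t\Delta}\nu\,dt,\qquad a=\db^*\psi .
$$
Then
\begin{equation}\label{step1}
\db a=\Delta\psi=\nu-\nu_R .
\end{equation}
Since $\ep R\leq1$, the short-time heat kernel estimates on $(X,g)$ give $|\psi|_0\lesssim R^2$ and
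\begin{equation}\label{heat}
|\nabla^j\nu_R|_0\lesssim R^{-j}\qquad(0\leq j\leq3).
\end{equation}
Interior estimates for (\ref{step1}) then give $|a|_{1,\ga}\lesssim R^2$.

\medskip
\noindent{\em Step 2: remove the average.}
Let $\varphi$ be the real anti-invariant form with $-2\pi i\,k\,\varphi^{0,2}=\nu_R$. The $g$-norm of $\varphi$ is the $g_k$-norm of $k\varphi$. So (\ref{heat}) says that $\|\varphi\|_{C^j(g)}\lesssim(\ep R)^{-j}$ for $j\leq3$. Take $\theta=1/16$, so that $(\ep R)^{-\theta}\leq R^{1/2}$. Interpolation gives
$$
\|\varphi\|_{C^{j,\theta}(g)}\lesssim R^{1/2}(\ep R)^{-j}\qquad(0\leq j\leq2).
$$
Apply Lemma~\ref{hodge} to $(\varphi,y)$ to get $W$ and $h$, and put $\mu=\mu_W+JK_h$. Returning to $g_k$, we find
\begin{equation}\label{Wbounds}
\ep|W|_0+|\nabla W|_\ga+\|h\|+|\mu|_\ga\lesssim R^{1/2},\qquad
|\nabla\mu|_\ga\lesssim R^{-1/2}.
\end{equation}
Since $\mu\cdot\w_k=k\varphi$, Lemma~\ref{identity}a gives
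\begin{equation}\label{step2}
\db(\partial s\circ\mu)=\nu_R\,s+O(R^{-1/2}).
\end{equation}

\medskip
\noindent{\em Step 3: solve for what remains.}
The $L_k$-valued $(0,1)$-form
$$
b'=b-a\,s-\partial s\circ\mu
$$
satisfies $|b'|_\ga\lesssim R^2$. Note that $\ep R^2=R^{-6}$. By Lemma~\ref{extension}, (\ref{step1}) and (\ref{step2}),
$$
\db b'=\nu s-(\nu-\nu_R)s-\nu_Rs+O(\ep R^2+R^{-1/2})=O(R^{-1/2}).
$$
Lemma~\ref{vanishing} therefore provides a section $\sigma'$ with $|\sigma'|_{1,\ga}\lesssim R^2$ and $\db\sigma'=b'+O(R^{-1/2})$.

\medskip
Now let $V$ be the restriction of $W+n(\sigma+\sigma')$ to $Z$, and set $P(\xi,y)=(V,h)$. By (\ref{Wbounds}) and the bounds on $\sigma$ and $\sigma'$, we have $\|P\|\lesssim R^2$. By Lemma~\ref{linearization},
\begin{align*}
\cL(V,h)&=\rho\big(\partial s\circ\mu+\db\sigma+\db\sigma'\big)+O(\ep R^2)\\
&=\rho\big(\db\sigma+b-a\,s\big)+O(R^{-1/2})\\
&=\xi+O(R^{-1/2}),
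\end{align*}
where the last line uses $s=0$ on $Z$. Moreover $V(x_i)-y_i=n(\sigma+\sigma')(x_i)$ has $g$-length $\lesssim\ep R^2$. Hence $\|d\cF_0P-1\|\lesssim R^{-1/2}$. For large $k$ this is at most $\frac12$, and we can take $Q=P(d\cF_0P)^{-1}$.
\qed

\section{The Existence Theorem}

The loss $\ep^{-1/4}$ in Proposition~\ref{inverse} is small enough, compared with the initial error $\ep$, for a contraction argument.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}.}
Write $\cF=\cF(0,0)+d\cF_0+\mathcal N$, and consider the map
$$
\zeta\mapsto-\cF(0,0)-\mathcal N(Q\zeta)
$$
on the ball of radius $c\ep$ in $\mathcal Y$, where $c$ is fixed so that $\|\cF(0,0)\|\leq c\ep/2$. By Lemma~\ref{quadratic} and Proposition~\ref{inverse}, its Lipschitz constant is $\lesssim\|Q\|^2\ep\lesssim\ep^{1/2}$. For large $k$ it therefore has a fixed point $\zeta$. Then $(V,h)=Q\zeta$ satisfies
\begin{equation}\label{solution}
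\cF(V,h)=0,\qquad\|(V,h)\|\lesssim\ep^{3/4}.
\end{equation}

The maps $u_{tV}$, $0\leq t\leq1$, are $C^{1,\ga}$ immersions. So $u=u_V$ represents $k\Omega+A$, which is orthogonal to $\cH$. It passes through $S$ and has $J_h$-invariant tangent planes. By Lemma~\ref{localization} these planes are $J$-invariant, and by (\ref{solution}) they have the complex orientation. The pullback of $J$ is a H\"older continuous almost complex structure on $Z$, so it has $C^{1,\ga}$ isothermal coordinates. In these coordinates $u$ is a $J$-holomorphic immersion, and is smooth by elliptic regularity.

Next we show that $u$ is an embedding. Since $Z$ is connected, $u$ is a cover, of some degree $q$, of a simple curve $C$. The cover is unbranched and $C$ is immersed because $du$ never vanishes. Let $e$ be the normal Euler number of $C$. By positivity of intersections, $e\leq C\cdot C$, with equality only if $C$ is embedded \cite{MS}. On the other hand $u$ is regularly homotopic to the embedding of $Z$, so
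$$
q\,e=Z\cdot Z=q^2\,C\cdot C .
$$
For large $k$ this number is positive. Hence $q=1$ and $e=C\cdot C$, so $C_k=u(Z)$ is embedded.

Finally, the $g$-area of $Z$ is $\lesssim k$. By (\ref{solution}), the integrals of a fixed 2-form over $C_k$ and over $Z$ differ by $\lesssim k\ep^{3/4}$. Lemma~\ref{dense} then shows that $\frac1kC_k\to\w$.
\qed

\noindent{\bf Proof of Corollary~\ref{lefschetz}.}
Both (a) and (c) imply (b), since anti-invariant forms have zero wedge product with invariant forms and vanish on complex lines. Assume (b). Theorem~\ref{main} gives curves in the classes $k\Omega+A$ and $k\Omega$, which proves (c).

The implication from (b) to (a) is in \cite{DLZ}, and can be seen as follows. Let $\beta$ be a closed form representing $A$. By the proof of Lemma~\ref{hodge}, we can change $\beta$ by an exact form so that $\beta^-\in\cH$. Then $\|\beta^-\|^2_{L^2}=\int\beta\wedge\beta^-=0$.
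\qed

\noindent{\bf Proof of Corollary~\ref{generic}.}
Let $\w$ be any $J$-compatible symplectic form. Since $\cH=0$, the argument just given represents a basis of $H^2(X;\mathbb R)$ by closed $J$-invariant forms. Adding small combinations of these to $\w$ gives $J$-compatible symplectic forms with rational class that converge to $\w$. Now apply Theorem~\ref{main} and Corollary~\ref{lefschetz} to integral multiples of these forms.
\qed

\section{Compatible structures with no curves of low degree}

The constants in Lemma~\ref{hodge} blow up near an almost complex structure at which $\cH$ jumps. We finish by showing that $k_0$ can blow up as well. As in \cite{LP}, we make the real part of a holomorphic 2-form positive on curves whose class it annihilates. For compatible structures this can be arranged only after integrating over the curve.

Let $(X,\w,J_0)$, $\alpha$, $p$ and $\Lambda$ be as in Theorem~\ref{sharp}, and let $D$ be the zero set of $\alpha$. Let $\mathcal Z$ be the set of effective divisors of area at most $\Lambda$ whose support contains $p$. By Bishop's theorem and monotonicity, it is compact in the weak topology of currents.

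\begin{lemma}\label{separate}
There is a smooth real $(1,1)$-form $\kappa$, compactly supported in $X\setminus D$, such that $\kappa\wedge\w=0$ and $\int_Y\kappa>0$ for all $Y\in\mathcal Z$.
\end{lemma}
\pf The closed convex hull of $\mathcal Z$ is a compact set of closed positive $(1,1)$-currents. By monotonicity, each of them has mass at least $cr^2$ in the closed ball of radius $r$ about $p$, for all small $r$.

Suppose that there is no such $\kappa$. By the Hahn-Banach theorem, some current $T$ in this hull annihilates all primitive $(1,1)$-forms with compact support in $X\setminus D$. On $X\setminus D$ we then have $T=f\w$ for a measure $f$. Since $T$ is closed, $df\wedge\w=0$, so $f$ is locally constant. The mass of $T$ in the ball of radius $r$ about $p$ is then at most a multiple of $r^4$, a contradiction.
\qed

\noindent{\bf Proof of Theorem~\ref{sharp}.}
For small $t$, the forms ${\rm Re}\,\alpha-t\kappa$ and ${\rm Im}\,\alpha$ span an oriented plane on which the wedge product is positive definite, at each point of $X\setminus D$. Such a plane is the space of anti-invariant forms of a unique almost complex structure $J_t$ near $J_0$. Outside the support of $\kappa$ we have $J_t=J_0$. So $J_t$ extends over $D$ and converges smoothly to $J_0$ as $t\to0$. Both forms have zero wedge product with $\w$. Hence $\w$ is $J_t$-invariant, and $J_t$ is $\w$-compatible for small $t$.

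Suppose that for a sequence of positive $t_j\to0$ there are $J_{t_j}$-holomorphic curves $C_j$ through $p$ with area at most $\Lambda$. We may take them to be irreducible and simple. The area bound leaves finitely many homology classes, and the adjunction inequality then bounds the genus. By Gromov compactness, a subsequence converges as currents to some $Y\in\mathcal Z$, with $[C_j]=[Y]$. This class has type $(1,1)$ for $J_0$, and ${\rm Re}\,\alpha-t_j\kappa$ vanishes on $C_j$. Thus
$$
0=\int_{C_j}{\rm Re}\,\alpha=t_j\int_{C_j}\kappa .
$$
In the limit $\int_Y\kappa=0$, contrary to Lemma~\ref{separate}. So $J_t$ has the required property for all small $t>0$.
\qed

\end{document}
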